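\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\ft}{\mathfrak t}

\begin{document}

\begin{center}
{\Large The symplectic leaves and the modular class\\[3pt] of a projective Poisson manifold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the birational structure of the symplectic foliation of an arbitrary holomorphic Poisson structure, twisted or not, on a simply connected projective manifold. We deduce that the modular class is represented by a vector field whose flow is rational. The proof rests on a positivity theorem valid for every holomorphic foliation of a projective manifold.\medskip\\
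{\it R\'esum\'e.} Nous d\'eterminons la structure birationnelle du feuilletage symplectique de toute structure de Poisson holomorphe, tordue ou non, sur une vari\'et\'e projective lisse simplement connexe. Il en r\'esulte que la classe modulaire est repr\'esent\'ee par un champ de vecteurs \`a flot rationnel. La preuve repose sur un th\'eor\`eme de positivit\'e pour les feuilletages holomorphes.
\end{abstract}

\section{Introduction}

The purpose of this paper is to describe the general symplectic leaves and the modular class of every holomorphic Poisson structure on a simply connected projective manifold. No assumption is made on the dimension, the rank or the singularities, and the structure may be twisted by a rational $3$-form. The results apply to all Fano manifolds, and to all polynomial Poisson brackets of degree at most $2$ on $\C^n$.

The {\it modular class} is the obstruction to the existence of a volume form preserved by the hamiltonian flows. It was introduced by Weinstein \cite{W} and extended to Lie algebroids by Evens, Lu and Weinstein \cite{ELW}. Kosmann-Schwarzbach and Laurent-Gengoux \cite{KL} defined it for the twisted Poisson structures of \cite{SW}, and found an explicit representative, $Z_{\pi,\psi,\lambda}$. Where the rank is maximal, the class measures the transverse dynamics of the symplectic foliation. In order to determine it, one must therefore know which foliations occur, and in what way their leaves can fail to be algebraic.

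On projective manifolds, this question has been answered in special cases. The Poisson structures on $\PP^3$ were described by Cerveau and Lins Neto \cite{CL} and by Polishchuk \cite{Po}, and those on Fano threefolds of Picard rank one by Loray, Pereira and Touzet \cite{LPT1}. The last three authors then found the structure of the foliations of codimension one with trivial canonical class \cite{LPT2}. Druel, Pereira, Pym and Touzet studied compact symplectic leaves \cite{DPPT1} and regular numerically flat foliations \cite{DPPT2}. We know of no earlier description in arbitrary rank and corank.

We shall prove that the transcendence of the leaves has only two sources, the constant brackets on the groups $\Gm^a\times\Ga^b$, and the cotangent bundles of foliations. More precisely, there is a rational map
$$f:X\dashrightarrow B_0\times\Gm^a\times\Ga^b$$
whose general fibers are tangent to the symplectic leaves, and which sends the bivector to a family of translation-invariant bivectors on the group. The hamiltonian flow of each rational function on $B_0$ depends rationally on both time and the initial point (Theorem \ref{structure}). Thus, either the leaves are the level sets of explicit functions made of rational functions and their logarithms, or the function field contains a canonical pair, $\{q,p\}=1$, where $q$ generates a birational action of $\Ga$. In all cases, there is a rational volume form whose modular vector field has a rational flow (Theorem \ref{modular}).

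These results follow from a general theorem. Let $F$ be any foliation of a projective manifold, and let $Q$ be the quotient of $F$ by its largest subfoliation with algebraic leaves. We show that {\it $Q^*\otimes\det Q^*$ is weakly positive}, and therefore that {\it $Q$ is numerically flat as soon as its degree is non-negative}. That $\det Q^*$ is pseudo-effective is due to Campana and P\u aun \cite{CP}, after the work of Miyaoka, Bogomolov and McQuillan \cite{BM} and Bost \cite{Bo}. In degree zero, the closest earlier results are the algebraicity theorems of Druel \cite{Dr} and of H\"oring and Peternell \cite{HP}, which rely on the stability of the tangent sheaf and of its symmetric powers. The theorem proved here requires no stability.

After recalling some known facts in Section \ref{prelim}, we prove the positivity theorem in Section \ref{jets}. We combine the counting argument of \cite{BM} \cite{Bo} with Demailly's method of separating jets by Seshadri constants (see \cite[Chapter 5]{La}), and we use weighted versions of the Wronskians of Pereira \cite{Pe}. In Section \ref{nonneg}, we integrate the flat quotient to an action of a commutative group. Section \ref{poisson} contains the structure theorem, and Section \ref{secmod} the determination of the modular class. The examples of Section \ref{examples} show that both sources of transcendence occur.

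\section{Preliminaries: foliations, positivity and formal functions}\label{prelim}

Throughout, $X$ is a connected complex projective manifold of dimension $n\geqslant2$, and $H$ is a very ample line bundle, with respect to which degrees and slopes are taken. A Zariski open set is {\it big} if its complement has codimension at least $2$. Holomorphic sections of a reflexive sheaf over a big open set extend to $X$.

A {\it foliation} is a saturated involutive subsheaf of $T_X$. It is a subbundle on a big open set. If $R\subset F$ are foliations, Lie derivation along $R$ defines the {\it Bott connection} on $F/R$. A {\it fibration} is a dominant rational map $f:X\dashrightarrow B$ with irreducible general fibers. A foliation to which these fibers are tangent is the inverse image, $f^{-1}G$, of a foliation $G$ of $B$.

A reflexive sheaf $\mathcal E$, locally free at $x$, is {\it weakly positive at $x$} if there are positive integers $d$ and $e$, with $e/d$ arbitrarily small, such that $(S^d\mathcal E)^{**}\otimes H^e$ is generated at $x$ by its global sections. It is {\it weakly positive} if this holds at some point. For a line bundle, this means pseudo-effective.

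We shall use the following known results.

\medskip
\noindent{\bf (A)} \cite[Section 2]{LPT2} Every foliation $F$ can be written $F=f^{-1}G$, where $f:X\dashrightarrow B$ is a fibration onto a projective manifold, and no algebraic curve through a very general point of $B$ is tangent to $G$. The foliation $R\subset F$ by the fibers of $f$ is the {\it algebraic part} of $F$.

\medskip
\noindent{\bf (B)} A weakly positive reflexive sheaf on $X$ whose real first Chern class vanishes is a numerically flat vector bundle \cite[Theorem 1.2]{HIM}. Such a bundle is a successive extension of unitary flat bundles \cite[Theorem 1.18]{DPS}. If $X$ is simply connected, it is therefore trivial, since $H^1(X,\cO)=0$.

\medskip
\noindent{\bf (C)} By a {\it general curve} we mean the intersection $C$ of $n-1$ general divisors of a fixed high power of $H$. The general curves lie in any given big open set, and they cover a dense Zariski open set. The Harder--Narasimhan filtration of a given torsion-free sheaf restricts to that of its restriction to $C$ \cite{Fl}. A bundle on $C$ is ample (resp., nef) if and only if all the slopes of this filtration are positive (resp., non-negative) \cite[Section 6.4]{La}.

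\medskip
\noindent{\bf (D)} Let $C$ be a smooth connected curve in a projective manifold $Y$. The field $\widehat K$ of formal rational functions along $C$ contains the germs along $C$ of meromorphic functions. If the normal bundle of $C$ is ample, then $\widehat K$ is a finite extension of $\C(Y)$ \cite[Section 6]{Ha}. If $C$ is the inverse image of a line under a finite surjective morphism to a projective space, as is a general curve, then $\widehat K=\C(Y)$ \cite[Theorems 2.7 and 3.3]{HM}.

\medskip
\noindent{\bf (E)} \cite[Theorems 2 and 10]{Ro} Let a connected commutative linear algebraic group $T$, with Lie algebra $\ft$, act rationally on a variety $B$, and let $K_0=\C(B_0)$ be the field of invariants. Then $B\dashrightarrow B_0$ separates the general orbits and has a rational section. Its generic fiber is thus birational to a quotient group of $T_{K_0}$, and this group is of the form $\Gm^a\times\Ga^b$. In other words,
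$$\C(B)=K_0(x_1,\dots,x_a,y_1,\dots,y_b),$$
and the $K_0$-span of the vector fields defined by $\ft$ has the basis $x_i\partial_{x_i}$, $\partial_{y_j}$.

\section{Jets along a transcendental leaf}\label{jets}

\subsection{Separation of jets}

\begin{lemma}\label{sep}
Let $A$ be a very ample line bundle on a projective manifold $B$. Let $\Lambda$ be a germ at $b$ of an analytic submanifold which contains no branch at $b$ of an algebraic curve. For each positive integer $a$, there is a positive integer $k$ such that the restriction map
$$H^0(B,A^k)\to A^k\otimes\cO_{\Lambda,b}/\m^{ak}$$
is onto, where $\m$ denotes the maximal ideal.
\end{lemma}

\begin{proof}
The ideal $J_l=I_\Lambda+\m^l$ has finite colength, so it defines an algebraic ideal sheaf on $B$. For an irreducible curve $\Gamma\subset B$, let $e_l(\Gamma)$ be the degree of the divisor that $J_l$ defines on the normalization of $\Gamma$,
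$$e_l(\Gamma)=\sum_\gamma\min({\rm ord}_\gamma I_\Lambda,\ l\,{\rm ord}_\gamma\m),$$
where $\gamma$ runs over the branches at $b$. For a closed algebraic subset $Y$, set
$$\epsilon_l(Y)=\sup_{\Gamma\subset Y}\frac{e_l(\Gamma)}{l\,(A\cdot\Gamma)},$$
with the value $0$ if $Y$ is finite. This number is at most $1$, and is non-increasing in $l$. We show that it tends to $0$, by induction on $d=\dim Y$.

We may assume that $Y$ is irreducible, contains $b$, and that $d\geqslant1$. The germ $Y\cap\Lambda$ has dimension at most $d-1$. Otherwise $\Lambda$ would contain a local component of $Y$, and cutting by $d-1$ general hyperplanes through $b$ would give a branch of an algebraic curve in $\Lambda$. Hence, for a fixed positive integer $c$, the length of $\cO_Y/J_{ck}\cO_Y$ is $O(k^{d-1})$. Since $h^0(Y,A^k)$ grows like $k^d$, for some $k$ there is a non-zero section $s$ of $A^k\otimes J_{ck}\cO_Y$. If $s$ does not vanish identically on $\Gamma$, then $e_{ck}(\Gamma)\leqslant k\,(A\cdot\Gamma)$. Therefore, for $l\geqslant ck$,
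$$\epsilon_l(Y)\leqslant\max\big(1/c,\ \epsilon_l(\{s=0\})\big).$$
Since $c$ is arbitrary, the induction is complete.

Now choose a positive integer $t$ such that $\epsilon_{at}(B)<1/a$, and set $J=J_{at}$. Let $\mu:B'\to B$ be the blow-up of $J$, with $J\cO_{B'}=\cO(-D)$. The divisor $-D$ is $\mu$-ample, and $D$ has degree $e_{at}(\Gamma)$ on the strict transform of $\Gamma$. So $\tau\mu^*A-D$ is nef for $\tau=at\,\epsilon_{at}(B)<t$, and ample for large $\tau$. Hence it is ample for $\tau=t$.

For large $i$, the direct image of $\cO(-iD)$ is $J^i$ and its higher direct images vanish \cite[Lemma 5.4.24]{La}. Serre's vanishing theorem then gives $H^1(B,A^{ti}\otimes J^i)=0$ for large $i$. Since $J^i\subset I_\Lambda+\m^{ati}$, we can take $k=ti$.
\end{proof}

\subsection{Wronskians}\label{wronsk}

Let $f:X\dashrightarrow B$ be a fibration onto a projective manifold, $R$ the foliation by its fibers, and $G$ a foliation of $B$ of rank $p\geqslant1$. Set $F=f^{-1}G$ and $Q=F/R$. Let $X^\circ$ be the big open set where $f$ is defined and where $R$ and $F$ are subbundles. Choose $A$ very ample on $B$. The line bundles
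$$L=\det Q^*\qquad\mbox{and}\qquad M=f^*A$$
extend from $X^\circ$ to $X$.

\begin{definition}
A point $x\in X^\circ$ is {\em transcendental} if $f$ is a submersion at $x$, the foliation $G$ is regular at $b=f(x)$, and the germ of its leaf at $b$ contains no branch of an algebraic curve.
\end{definition}

\begin{proposition}\label{W}
Let $x$ be a transcendental point and let $\epsilon>0$. There exist positive integers $m$, $r$ and $k$, with $kr\leqslant\epsilon m$, and the following sections over $X^\circ$,

a) a section $w_0$ of $L^m\otimes M^{kr}$ which does not vanish at $x$,

b) finitely many sections $w_i$, $i\geqslant1$, of $S^{2m+r}Q^*\otimes L^{2m}\otimes M^{2kr}$, whose values at $x$, considered as polynomials on $Q_x$, have no common zero other than $0$.

\noindent Where $f$ is a submersion to the regular locus of $G$, these sections are pull-backs of sections of the corresponding bundles on $B$.
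\end{proposition}

\begin{proof}
Near each point of $X^\circ$ there are coordinates $(z,u,w)$ such that $R$ is spanned by the $\partial_z$, and $F$ by the $\partial_z$ and the $\partial_u$. For $y\in X^\circ$, let $\mathcal A_y$ be the ring of germs at $y$ of functions on the leaf of $F$ which are constant along $R$. It is the ring of convergent series in $u-u(y)$, and its maximal ideal satisfies $\m/\m^2=Q_y^*$. Since $f$ is constant along $R$, so are the transition functions of $M$. The germs of sections of $M^k$ on the leaf which are constant along $R$ therefore form a free $\mathcal A_y$-module of rank one, $\mathcal A_y(k)$.

Fix an integer $j\geqslant2$, and set
$$r=\binom{j+p-1}{p},\qquad m=\binom{j+p-1}{p+1}=\frac{j-1}{p+1}\,r .$$
For any bundle $V$ of rank $p$, the bundle $\bigoplus_{i<j}S^iV$ has rank $r$ and determinant $(\det V)^m$.

The spaces $\mathcal A_y(k)/\m^j\mathcal A_y(k)$ form a holomorphic vector bundle $\mathcal J$ on $X^\circ$, filtered with quotients $S^iQ^*\otimes M^k$, $i<j$. Thus
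\begin{equation}\label{det1}
\det\mathcal J=L^m\otimes M^{kr}.
\end{equation}

Let $\PP\to X^\circ$ be the bundle of lines $\ell\subset Q_y$, and let $\cO(1)$ be the line bundle with fiber $\ell^*$. To $\ell$ we attach the ideal
$$\n=\{g\in\m\ :\ dg|_\ell=0\}\subset\mathcal A_y.$$
In adapted coordinates, $\n=(u_1^2,u_2,\dots,u_p)$. The spaces $\n/\m\n$ form a bundle $V$ of rank $p$ on $\PP$. It has the subbundle $\m^2/\m\n=\cO(2)$, with quotient $\n/\m^2=\ell^\perp$, so that $\det V=L\otimes\cO(1)$. Since $\n$ is generated by a regular sequence,
$$\n^i/\m\n^i=S^iV\qquad\mbox{and}\qquad\m\n^i/\n^{i+1}=S^iV\otimes\cO(1).$$
The spaces $\mathcal A_y(k)/\n^j\mathcal A_y(k)$ therefore form a bundle $\mathcal J'$ of rank $2r$ on $\PP$, with
\begin{equation}\label{det2}
\det\mathcal J'=\cO(2m+r)\otimes L^{2m}\otimes M^{2kr}.
\end{equation}

Each element of $H^0(B,A^k)$ defines a section of $\mathcal J$ and a section of $\mathcal J'$. At the point $x$, the ring $\mathcal A_x$ is the local ring of the leaf of $G$ at $f(x)$. Choose an integer $a\geqslant2$ with $(p+1)/(a-1)\leqslant\epsilon$, let $k$ be given by Lemma \ref{sep} for the integer $2a$, and take $j=ak$. Then $kr\leqslant\epsilon m$. Since $\m^{2j}\subset\n^j\subset\m^j$, the above sections generate $\mathcal J$ at $x$, and they generate $\mathcal J'$ at every point of the fiber of $\PP$ over $x$. By \eqref{det1} and \eqref{det2}, their exterior products of top degree are the required sections. The last assertion holds because the same construction can be made on $B$.
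\end{proof}

\subsection{The positivity theorem}

\begin{theorem}\label{positivity}
In the situation of Section \ref{wronsk}, the sheaves $\det Q^*$ and $Q^*\otimes\det Q^*$ are weakly positive at every transcendental point. In particular, they are weakly positive whenever $Q$ is the quotient of a foliation by its algebraic part.
\end{theorem}

\begin{proof}
Choose $c\geqslant1$ such that $H^c\otimes M^{-1}$ and $H^c\otimes L$ are globally generated, and apply Proposition \ref{W}. From $w_0$ we obtain a section of $L^m\otimes H^{ckr}$ which does not vanish at $x$. This proves the assertion for $L$.

Set $\mathcal E=Q^*\otimes L$, $d=2m+r$ and $e=c(2k+1)r$, so that $e/d\leqslant2c\epsilon$. From the $w_i$ we obtain sections of $(S^d\mathcal E)^{**}\otimes H^e$ whose values at $x$ span a space $U$ of forms of degree $d$ with no common non-trivial zero. By the Nullstellensatz, there is an integer $d_0$ such that $S^{ld+d_0}\mathcal E_x=U^l\cdot S^{d_0}\mathcal E_x$ for all $l$. Choose $e_0$ such that $(S^{d_0}\mathcal E)^{**}\otimes H^{e_0}$ is globally generated. Then $(S^{ld+d_0}\mathcal E)^{**}\otimes H^{le+e_0}$ is generated at $x$, and we conclude by taking $l$ large and $\epsilon$ small.

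When $R$ is the algebraic part of $F$, a very general point is transcendental, by (A).
\end{proof}

\begin{remark}
Take for $f$ the identity. The theorem then states that, through {\em every} regular point of a foliation $F$ where $\det F^*$ or $F^*\otimes\det F^*$ fails to be weakly positive, there passes an algebraic curve tangent to $F$.
\end{remark}

\section{Foliations of non-negative degree}\label{nonneg}

In this section, $F=f^{-1}G$ is written as in (A), $R$ is its algebraic part and $Q=F/R$. The field $K=\C(B)\subset\C(X)$ is the field of rational first integrals of $R$.

\subsection{Flatness}

\begin{theorem}\label{flat}
If $\deg Q\geqslant0$, then $Q^{**}$ is a numerically flat vector bundle.
\end{theorem}

\begin{proof}
By Theorem \ref{positivity}, the line bundle $L=\det Q^*$ is pseudo-effective. Since its degree is non-positive, it is numerically trivial. So $Q^*\otimes L$ is weakly positive with vanishing first Chern class, and (B) applies.
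\end{proof}

For the rest of the section, we assume that $X$ is simply connected and that $\deg Q\geqslant0$. Then $Q^{**}$ is trivial, and we set $\fv=H^0(X^\circ,Q)$. An element of $\fv$ is a derivation from $K$ to $\C(X)$.

\begin{lemma}\label{descent}
The elements of $\fv$ map $K$ into $K$. They form a Lie algebra of rational vector fields on $B$ which spans $G$ at a general point.
\end{lemma}

\begin{proof}
We may assume that $Q\neq0$. Let $x$ be a very general point, $b=f(x)$, and let $\Phi$ be the closure in $X$ of the fiber through $x$. On a dense open subset of $\Phi$, the map $df$ identifies $Q$ with the constant bundle with fiber $G_b$. In a basis of $G_b$, an element $\xi$ of $\fv$ has components $\xi_1,\dots,\xi_p\in\C(\Phi)$, and a trivialization $\delta$ of $\det Q$ has a single component, $\phi\in\C(\Phi)^*$. We shall show that these functions are constant.

Choose $s\in H^0(B,A)$ with $s(b)\neq0$, and consider it as a section of $M$ on $X$. Let $v$ be a divisorial valuation of $\C(\Phi)$. Any section of a line bundle on $X$ has a non-negative order along $v$, and the order $v(s)$ is finite.

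Apply Proposition \ref{W}. The contraction of $w_0$ with $\delta^m$ is a global section of $M^{kr}$, whose restriction to $\Phi$ is a non-zero constant multiple of $\phi^ms^{kr}$. Hence $v(\phi)\geqslant-\epsilon\,v(s)$. Since $\epsilon$ and $v$ are arbitrary, $\phi$ has no poles and is constant.

Similarly, the contraction of $w_i$ with $\xi^{2m+r}\otimes\delta^{2m}$ is a global section of $M^{2kr}$. Its restriction to $\Phi$ is $P_i(\xi_1,\dots,\xi_p)\,s^{2kr}$, where the $P_i$ are forms of degree $2m+r$, with constant coefficients and no common non-trivial zero. Therefore
$$(2m+r)\min_lv(\xi_l)=\min_iv\big(P_i(\xi_1,\dots,\xi_p)\big)\geqslant-2kr\,v(s),$$
and the $\xi_l$ are constant as well.

Thus, for $g\in K$, the function $\xi(g)$ is constant on the very general fibers, and belongs to $K$. In other words, $\xi$ is parallel for the Bott connection. The bracket of two parallel sections of $Q$ over $X^\circ$ is again a section of $Q$ over $X^\circ$, so $\fv$ is a Lie algebra.
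\end{proof}

\subsection{The commutative group}

\begin{theorem}\label{group}
Assume that $X$ is simply connected and that $\deg Q\geqslant0$. On a suitable birational model of $B$, there is an action of a connected commutative linear algebraic group $T$ whose Lie algebra contains $\fv$, and in which $\exp\fv$ is Zariski dense.
\end{theorem}

\begin{proof}
We may assume that $Q\neq0$. For a non-zero finite-dimensional subspace $W\subset K$, let $D(W)$ be the least divisor on $X$ such that ${\rm div}(g)+D(W)\geqslant0$ for all non-zero $g\in W$. The dimension of $W$ is bounded in terms of $\deg D(W)$, because the multiplicity of an effective divisor at a point is at most its degree. Consider the spaces $W$ such that the ratios of their elements generate $K$. Among those for which $\deg D(W)$ has a given value, choose one of maximal dimension. It defines a birational map $\iota$ from $B$ onto a subvariety $\overline B\subset\PP(W^*)$ which lies in no hyperplane.

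\smallskip
{\it The local flows are birational.} Let $\xi\in\fv$, and let $C\subset X^\circ$ be a general curve, along which $\iota\circ f$ is defined. In a foliation chart for $R$, the parallel section $\xi$ is a holomorphic vector field on the local space of leaves, and each $g\in K$ is a meromorphic function on that space. Since $C$ is compact, the functions $g_t=g\circ\exp(t\xi)$ are defined and meromorphic on a neighborhood of $C$, for all $t$ in a disc which does not depend on $g$. By (D), $g_t$ is rational. It is constant along $R$, so $g_t\in K$. The maps $g\mapsto g_t$ thus form a local one-parameter group of automorphisms of $K$. Let $W_t$ be the image of $W$.

\smallskip
{\it They are projective transformations of $\overline B$.} For small $t$, the maps to projective space defined by the $W_t$ form a continuous family of holomorphic maps near $C$. Their degree on $C$, which is $D(W_t)\cdot C$, is therefore constant. By the maximality of $\dim W$,
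\begin{equation}\label{complete}
W_t=K\cap H^0\big(X,\cO(D(W_t))\big).
\end{equation}
Only finitely many prime divisors of $X$ have an image of codimension at least $2$ in $B$. Up to an integral combination of these, $D(W_t)$ is the pull-back of a divisor of $B$. Moreover ${\rm Pic}(B)$ is countable, since $B$, which is dominated by $X$, has no non-zero holomorphic $1$-form. By \eqref{complete}, the $W_t$ fall into countably many classes modulo multiplication by $K^*$. Uncountably many values of $t$ give the same class, and we can translate by one of them. So, in any small disc around $0$, there are uncountably many $t$ for which $W_t$ is in the class of $W$.

For those $t$, there is a projective transformation $\tau_t$ such that
\begin{equation}\label{proj}
\iota\circ\exp(t\xi)=\tau_t\circ\iota .
\end{equation}
Choose a small open subset of $B$ on which $\xi$ is holomorphic and $\iota$ is an embedding, and in it $\dim W+1$ points whose images are in general linear position. Imposing \eqref{proj} at these points defines $\tau_t$ holomorphically for all small $t$. Then \eqref{proj} holds for uncountably many $t$, hence for all small $t$. Thus $\fv$ is contained in the Lie algebra of the stabilizer of $\overline B$ in ${\rm PGL}(W^*)$, a linear algebraic group which acts faithfully on $\overline B$.

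\smallskip
{\it They commute.} The derived algebra $[\fv,\fv]$ is the Lie algebra of a connected algebraic subgroup \cite[Corollary 7.9]{Bor}. The orbits of this subgroup are algebraic and tangent to $G$, so they are points by (A). Hence $\fv$ is abelian, and we take for $T$ the Zariski closure of $\exp\fv$.
\end{proof}

\section{The symplectic foliation of a twisted Poisson structure}\label{poisson}

\subsection{Conventions}

We follow the notation of \cite{KL}. For a bivector $\pi$, we set $\langle\beta,\pi^\sharp\alpha\rangle=\pi(\alpha,\beta)$, $H_g=\pi^\sharp dg$ and $\{g,h\}=H_g(h)$. A {\it twisted Poisson structure} on $X$ will be a holomorphic bivector $\pi$, together with a closed rational $3$-form $\psi$, such that
$$\tfrac12[\pi,\pi]=(\wedge^3\pi^\sharp)\psi .$$
The Poisson structures are those with $\psi=0$. Away from the poles of $\psi$, the cotangent bundle is a Lie algebroid with anchor $\pi^\sharp$ and bracket
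\begin{equation}\label{bracket}
[\alpha,\beta]_{\pi,\psi}=\mathcal L_{\pi^\sharp\alpha}\beta-\mathcal L_{\pi^\sharp\beta}\alpha-d(\pi(\alpha,\beta))+\psi(\pi^\sharp\alpha,\pi^\sharp\beta,\cdot)
\end{equation}
(see \cite{SW} \cite{KL}). The saturation $E$ of the image of $\pi^\sharp$ is therefore a foliation, of even rank $2s$, which we call the {\it symplectic foliation} in the twisted case too. Where $E$ is a subbundle, $\pi$ is a section of $\wedge^2E$, non-degenerate at a general point. In particular, $\deg E\geqslant0$.

\begin{definition}
A rational vector field $v$ on $X$ has a {\em rational flow} if, for every $h\in\C(X)$, the series $\sum_jt^jv^j(h)/j!$ belongs to $\C(X)(t)$. It then generates a rational action of $\Ga$ on $X$.
\end{definition}

In the rest of the paper, $X$ is simply connected.

\subsection{The fibration}

Let $F\subset E$ be the largest term of the Harder--Narasimhan filtration of $E$ whose slopes are all non-negative, and set $N=(E/F)^*$. On a general curve, $F$ is nef and $N$ is ample or zero. The $\cO$-linear map $\wedge^2F\to E/F$ induced by the Lie bracket therefore vanishes, and $F$ is a foliation. Its quotients have non-negative degree, so the results of Section \ref{nonneg} apply to it. We keep the notations $f$, $B$, $K$, $R$, $Q$, $\fv$ and $T$, and we shrink the big open set $X^\circ$ so that $E$ is also a subbundle on it.

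\begin{proposition}\label{projects}
The map $f$ sends $\pi$ to an element $\pi_B$ of $\wedge^2\fv$, and $\pi^\sharp(N)\subset R$.
\end{proposition}

\begin{proof}
Let $\pi_B$ be the image of $\pi$ in $\wedge^2(E/R)$. The quotient of this bundle by $\wedge^2Q$ is an extension of $\wedge^2N^*$ by $Q\otimes N^*$. Since $Q$ is trivial, neither has a non-zero section on a general curve. Hence $\pi_B$ belongs to $H^0(X^\circ,\wedge^2Q)=\wedge^2\fv$. The elements of $N$ vanish on $Q$, so their contractions with $\pi_B$ vanish, which is the second assertion.
\end{proof}

Let $K_0=\C(B_0)$ be the field of invariants of $T$ in $K$, with $x_i$ and $y_j$ as in (E). We identify forms on $B_0$ with their pull-backs to $X$.

\subsection{Rational flows}

\begin{lemma}\label{G3}
Let $V$ be an ample vector bundle on a smooth projective curve $C$. On the total space of $V$, every germ along the zero section of a meromorphic function is rational.
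\end{lemma}

\begin{proof}
Write $\C(V)=\kappa(t)$, where $\kappa$ is the field of functions invariant under homotheties, and $t$ is a non-zero rational function which is linear on the fibers. By (D), applied in the projective completion of $V$, the field $\widehat K$ of formal rational functions along the zero section is finite over $\kappa(t)$. Expansion in homogeneous components embeds $\widehat K$ in $\kappa((t))$.

Thus $\widehat K$ is the function field of a geometrically connected finite covering of $\PP^1_\kappa$, which has an unramified point over $t=0$. The homotheties act on $\widehat K$, so the branch locus is invariant under all the maps $t\mapsto ct$, $c\in\C^*$. It is therefore contained in $\{0,\infty\}$. Such a covering is totally ramified over $0$, hence its degree is one.
\end{proof}

\begin{proposition}\label{flow}
For every rational $1$-form $\theta$ on $B_0$, the vector field $v=\pi^\sharp\theta$ is tangent to the fibers of $f$ and has a rational flow.
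\end{proposition}

\begin{proof}
The foliation $F$ is tangent to the fibers of $X\dashrightarrow B_0$. So the restriction of $\theta$ to $E$ is a rational section of $N$, parallel for the Bott connection along $R$. By Proposition \ref{projects}, $v$ is tangent to $R$. We may assume that $N\neq0$.

On the total space of $N$ over $X^\circ$, consider the holomorphic vector field whose value at $\eta$ is the horizontal lift, for the Bott connection, of $\pi^\sharp\eta\in R$. It vanishes on the zero section. Its flow at time $1$, followed by the projection, is therefore a holomorphic map ${\rm Exp}$ from a neighborhood of the zero section to $X$. Since $\theta$ is parallel,
$${\rm Exp}(t\theta_y)=\exp(tv)(y),$$
for small $t$, at each $y\in X^\circ$ where $\theta$ is regular.

Let $C$ be a general curve. By Lemma \ref{G3}, the restriction of ${\rm Exp}$ to $N|_C$ is a rational map, regular along the zero section. Let $h\in\C(X)$, and set $h_j=v^j(h)/j!$. Since the general curves cover a dense Zariski open set, the series $\sum_jh_j(y)t^j$ is a rational function of $t$, for all $y$ in such a set. Equivalently, the Hankel matrix $(h_{i+j}(y))_{i,j\geqslant0}$ has finite rank. A variety is not a countable union of proper subvarieties, so this rank is bounded on a Zariski dense set of points $y$. The matrix $(h_{i+j})$ then has finite rank over $\C(X)$, and $\sum_jh_jt^j\in\C(X)(t)$.
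\end{proof}

\subsection{The structure theorem}

\begin{theorem}\label{structure}
Let $(\pi,\psi)$ be a twisted Poisson structure on a simply connected projective manifold $X$. There exists a fibration
$$f:X\dashrightarrow B=B_0\times\Gm^a\times\Ga^b$$
with the following properties, where $x_i$ and $y_j$ are the coordinates of the last two factors, and $K_0=\C(B_0)$.

a) The symplectic foliation is the inverse image of a foliation $E_B$ of $B$. The latter projects onto a foliation $E_0$ of $B_0$, and it induces a translation-invariant foliation on the general fiber of $B\to B_0$.

b) The field $\C(B)$ is closed under the bracket, and its subfield $K_0$ is central in it. The functions
$$\frac{\{x_i,x_l\}}{x_ix_l},\qquad\frac{\{x_i,y_j\}}{x_i},\qquad\{y_j,y_l\}$$
belong to $K_0$.

c) For every rational $1$-form $\theta$ on $B_0$, the vector field $\pi^\sharp\theta$ has a rational flow. In particular, so does $H_q$ for every $q\in K_0$.

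\noindent If the sheaf $E$ is semistable for some polarization, then $f$ can be chosen so that $E_0=0$.
\end{theorem}

\begin{proof}
By (E), we may replace $B$ by the stated birational model. Since $R\subset E$, we can write $E=f^{-1}E_B$. The elements of $\fv$ are tangent to $E_B$, so $\exp\fv$ preserves $E_B$, and so does its Zariski closure $T$. The general orbits of $T$ are the fibers of $B\to B_0$, and a) follows.

The elements of $\fv$ are $K_0$-linear combinations of the $x_i\partial_{x_i}$ and the $\partial_{y_j}$, so b) follows from Proposition \ref{projects}. Part c) is Proposition \ref{flow}.

If $E$ is semistable, then $F=E$ because $\deg E\geqslant0$. In this case $E_B$ is spanned by $\fv$, and projects to zero.
\end{proof}

We call {\it Darboux functions} the multivalued functions
$$\sum_ic_i\log x_i+\sum_jc'_jy_j,\qquad c_i,\,c'_j\in K_0 .$$
By a), the intersection $E'$ of $E$ with the foliation by the fibers of $X\dashrightarrow B_0$ is defined, on a dense Zariski open set, by the differentials of finitely many elements of $K_0$ and of finitely many Darboux functions.

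\begin{corollary}\label{dichotomy}
If $E_0=0$, then on a dense Zariski open set the symplectic leaves are locally the common level sets of finitely many rational functions and Darboux functions. If $E_0\neq0$, there exist $p$ and $q\in\C(X)$ such that $\{q,p\}=1$ and $H_q$ has a rational flow, and $X$ is birational to a product with $\PP^1$.
\end{corollary}

\begin{proof}
In the first case, $E=E'$. In the second case, there is a function $q\in K_0$ with $H_q\neq0$, and we apply (E) to the action of $\Ga$ that $H_q$ generates.
\end{proof}

In the untwisted case, the second alternative can be made precise. The manifold is then obtained from one of the first kind by adjoining momenta along the foliation $E_0$.

\begin{corollary}\label{normal}
Assume that $\psi=0$. Let $q_1,\dots,q_h\in K_0$ be functions whose differentials form a basis of $E_0^*$ at the generic point, and let $K_1$ be the centralizer of $K_0$ in $\C(X)$. Then $\C(X)=K_1(p_1,\dots,p_h)$, where the $p_i$ are algebraically independent over $K_1$, and
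$$\{q_i,p_j\}=\delta_{ij},\qquad\{p_i,p_j\}\in K_1,\qquad\{p_i,K_1\}\subset K_1 .$$
The field $K_1$ is a Poisson field containing $\C(B)$. Its symplectic foliation is defined by elements of $K_0$ and by Darboux functions.
\end{corollary}

\begin{proof}
The vector fields $H_{q_i}$ are independent at a general point, they commute, and their common kernel is $K_1$. Their flows define a rational action of $\Ga^h$ whose general stabilizer is finite, hence trivial. The existence of the $p_i$ with $H_{q_i}(p_j)=\delta_{ij}$ follows from (E). Each $H_{q_i}$ is a derivation of the bracket, so $K_1$ is a Poisson subfield and the other two relations hold. By Theorem \ref{structure} b), $K_1$ contains $\C(B)$.

The differentials of the elements of $K_1$ span the annihilator of the $H_{q_i}$. Their hamiltonian vector fields therefore span the common kernel of the $dq_i$ in $E$, which is $E'$. The symplectic foliation of $K_1$ is the projection of $E'$, and the last assertion follows.
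\end{proof}

\section{The modular class}\label{secmod}

Let $\lambda$ be a rational volume form on $X$, i.e., a non-zero rational $n$-form. The modular vector field $Z_{\pi,\psi,\lambda}$ of \cite{KL} is then a rational vector field. When $\psi=0$, it sends a function $g$ to the divergence of $H_g$ with respect to $\lambda$. In general, by \cite[proof of Proposition 7.2]{KL}, it is characterized by
\begin{equation}\label{ELW}
2\,\langle\alpha,Z_{\pi,\psi,\lambda}\rangle\,\lambda\otimes\lambda=[\alpha,\lambda]_{\pi,\psi}\otimes\lambda+\lambda\otimes\mathcal L_{\pi^\sharp\alpha}\lambda,
\end{equation}
for all $1$-forms $\alpha$. The following lemma is the known relation between the modular class of a regular structure and the transverse volumes of its foliation (see \cite{W} \cite{KY}). We include its short proof.

\begin{lemma}\label{reeb}
Let $\nu=i_{\pi^s}\lambda$, a rational section of $\det(T_X/E)^*$. Then
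$$\mathcal L_{\pi^\sharp\alpha}\nu=\langle\alpha,Z_{\pi,\psi,\lambda}\rangle\,\nu .$$
\end{lemma}

\begin{proof}
We work on a dense open set where the rank of $\pi$ is $2s$. By \eqref{bracket}, the operators $[\alpha,\cdot\,]_{\pi,\psi}$ and $\mathcal L_{\pi^\sharp\alpha}$ preserve the conormal bundle of $E$, and they agree on it. On the quotient $E^*$, the first is conjugate by $\pi^\sharp$ to the Lie derivation of $E$, and the second is the Lie derivation of $E^*$. Up to a constant, $\lambda=\Omega\otimes\nu$, where $\Omega\in\det E^*$ is dual to $\pi^s$. Since $\wedge^{2s}\pi^\sharp$ maps $\Omega$ to a constant multiple of $\pi^s$, the two contributions of $\Omega$ to the right-hand side of \eqref{ELW} cancel. The two contributions of $\nu$ are equal, and the lemma follows.
\end{proof}

\begin{theorem}\label{modular}
For every twisted Poisson structure on a simply connected projective manifold, there is a rational volume form $\lambda$ whose modular vector field has a rational flow. More precisely, let $\nu_0$ be a non-zero rational section of $\det(T_{B_0}/E_0)^*$, and let $\theta$ be a rational $1$-form on $B_0$ such that $\mathcal L_\eta\nu_0=\theta(\eta)\,\nu_0$ for all $\eta$ tangent to $E_0$. Then $\lambda$ can be chosen so that
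$$Z_{\pi,\psi,\lambda}=-\pi^\sharp\theta .$$
In particular, $Z_{\pi,\psi,\lambda}=0$ for some $\lambda$ if $E$ is semistable, or if $X$ is not birational to a product with $\PP^1$.
\end{theorem}

\begin{proof}
At the generic point of $B$, the normal bundle $T_B/E_B$ maps onto the pull-back of $T_{B_0}/E_0$, compatibly with the Bott connections. The kernel has a basis consisting of the classes of elements $\zeta_1,\dots,\zeta_l$ of the Lie algebra of $T$. These classes are parallel, since $T$ preserves $E_B$. Define a rational section $\nu$ of $\det(T_B/E_B)^*$ by $i_{\zeta_1\wedge\dots\wedge\zeta_l}\nu=\nu_0$, and pull it back to $X$. Then $\mathcal L_\eta\nu=\theta(\eta)\,\nu$ for all $\eta$ tangent to $E$.

Let $\lambda$ be the rational volume form such that $i_{\pi^s}\lambda=\nu$. By Lemma \ref{reeb},
$$\langle\alpha,Z_{\pi,\psi,\lambda}\rangle=\theta(\pi^\sharp\alpha)=-\langle\alpha,\pi^\sharp\theta\rangle .$$
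The flow is rational by Theorem \ref{structure} c). In the last two cases of the statement we may take $E_0=0$, by Theorem \ref{structure} and Corollary \ref{dichotomy}, and then $\theta=0$ is admissible.
\end{proof}

\section{Examples}\label{examples}

\noindent{\bf Example 1. Leaves without algebraic curves.}
Assume that no algebraic curve through a very general point of $X$ is tangent to the symplectic foliation. Then $R=0$, so $\fv$ is an abelian Lie algebra of holomorphic vector fields on $X$ itself. By Proposition \ref{projects},
$$\pi=\sum_{i<j}c_{ij}\,\xi_i\wedge\xi_j,\qquad c_{ij}\in\C,\quad\xi_i\in H^0(X,T_X),\quad[\xi_i,\xi_j]=0 .$$
In particular $[\pi,\pi]=0$, whatever the form $\psi$. On $\PP^n$, such a structure is given by commuting linear vector fields. The basic case is the diagonal bracket $\{x_i,x_j\}=c_{ij}x_ix_j$, with $n$ odd and very general coefficients. Its general leaves are the level sets of the Darboux function $\sum_ic_i\log x_i$, where $(c_i)$ spans the kernel of the matrix $(c_{ij})$.

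\medskip

\noindent{\bf Example 2. A structure with no invariant rational volume form.}
Let $v=y^2\partial_x+z^2\partial_y+x^2\partial_z$. Jouanolou \cite{Jo} proved that the foliation defined by $v$ on $\PP^2$ has no invariant algebraic curve. The quadratic Poisson bivector $\partial_w\wedge v$ on $\C^4$ descends to $\PP^3$, and its symplectic foliation is the inverse image of Jouanolou's foliation under the linear projection.

If $Z_{\pi,0,\lambda}$ vanished for some rational $\lambda$, then by Lemma \ref{reeb} this foliation would be defined by a closed rational $1$-form. Such a form has poles, and they lie on an invariant surface. This surface would be a cone over an invariant curve, which is impossible. So the second alternative of Corollary \ref{dichotomy} occurs already on $\PP^3$, and the flow in Theorem \ref{modular} cannot always be made trivial.

\medskip

\noindent{\bf Example 3. Polynomial brackets of degree at most 2.}
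A bivector on $\C^n$ whose coefficients have degree at most $2$ is a sum of exterior products of affine vector fields, so it extends holomorphically to $\PP^n$. Theorems \ref{structure} and \ref{modular} therefore apply to all linear and quadratic Poisson brackets. Corollary \ref{normal} is a structure theorem for their fields of fractions, in the spirit of the Gelfand--Kirillov problem. It may be compared with the results of Goodearl and Launois \cite{GL}, which are more precise but assume a torus action and a triangular form of the bracket.

\medskip

\noindent{\bf Example 4. Bivectors tangent to a foliation.}
Let $E$ be any foliation of $X$, and let $\pi$ be a holomorphic bivector tangent to $E$ and generically non-degenerate on it. Extend the inverse of $\pi$ to a rational $2$-form $\omega$ on $X$. Then $\pi$ is twisted Poisson with $\psi=\pm d\omega$, and the above results apply. In particular, if the general leaf of a non-zero foliation $E$ contains no algebraic curve, such a bivector can exist only when $E$ is spanned by commuting holomorphic vector fields.

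\medskip

\noindent{\bf Remark.}
Theorems \ref{positivity} and \ref{flat} hold on every projective manifold. Simple connectedness is used to trivialize the flat bundle $Q^{**}$ and to construct the group $T$, and we have not proved the structure theorem without it. We do not know whether the factor $\det Q^*$ can be removed in Theorem \ref{positivity}. Finally, our results concern the general leaves. They do not settle Bondal's conjecture on the dimensions of the degeneracy loci, for which we refer to \cite{DPPT3}.

\end{document}
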